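\documentclass[12pt]{amsart}
\usepackage{a4wide}
\usepackage{mathtools,amsthm,amssymb}
\usepackage{hyperref}

\renewcommand{\P}{\mathcal{P}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\og}{\mathrm{OptGeo}}
\newcommand{\opt}{\mathrm{Opt}}
\newcommand{\geo}{\mathrm{Geo}}
\newcommand{\Ent}{\mathrm{Ent}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\spl}{\mathsf{s}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}
\title[Optimal maps in strict $CD(K,\infty)$ spaces]{Optimal transport maps in strict $CD(K,\infty)$ spaces and a counterexample for singular targets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that optimal maps between absolutely continuous measures exist in every strict $CD(K,\infty)$ space. In fact, a $CD(K,\infty)$ space has this property if and only if it satisfies an averaged form of the strict condition, and then a generic optimal plan is induced by an invertible map. Absolute continuity of the target cannot be dropped: we construct a compact $RCD(K,\infty)$ space with branching geodesics, an absolutely continuous measure on it, and a target to which there is no optimal map.
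\end{abstract}
\maketitle

\section{Introduction}

Let $\mu_0$ and $\mu_1$ be probability measures on a complete separable metric space $(X,d)$. The quadratic transport problem of Kantorovich is to minimise
\[
\int_{X\times X}d^2(x,y)\dd\sigma(x,y)
\]
among the measures $\sigma$ with marginals $\mu_0$ and $\mu_1$. The problem of Monge asks for a minimiser that does not split mass, that is, one of the form $(\id,T)_\#\mu_0$. Such a $T$ is called an optimal map.

In Euclidean spaces and on Riemannian manifolds an optimal map exists as soon as $\mu_0$ is absolutely continuous, by the theorems of Brenier \cite{Brenier} and McCann \cite{McCann}. Under synthetic lower Ricci curvature bounds, existence theorems were obtained by Gigli \cite{Gigli} for non-branching spaces, by Rajala and Sturm \cite{RS} for strong $CD(K,\infty)$ spaces, by Gigli, Rajala and Sturm \cite{GRS} for $RCD^*(K,N)$ spaces, and by Cavalletti and Mondino \cite{CM} for essentially non-branching spaces with the measure contraction property; see also \cite{Kell,LMS}. In all these results the optimal plan is unique, so they leave out spaces as simple as the plane with the supremum norm.

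Schultz \cite{Schultz} proved an existence theorem which does not rely on uniqueness. The \emph{strict} $CD(K,\infty)$ condition asks for one optimal dynamical plan all of whose reweightings satisfy the entropy inequality between the times $0$, $t$ and $1$. Schultz's \emph{very strict} condition asks for this between any three times, and under it he found an optimal map between any two absolutely continuous measures. Magnabosco \cite{Magnabosco} then showed that the plain $CD(0,\infty)$ condition is not enough. Our first result settles the case in between.

\begin{theorem}\label{thm:strict}
In a strict $CD(K,\infty)$ space $(X,d,\m)$, any two absolutely continuous measures $\mu_0,\mu_1\in\P_2(X)$ are joined by a plan $\pi\in\og(\mu_0,\mu_1)$ that is induced by a map from each of its two ends.
\end{theorem}

The proof uses the strict inequality only at $t=1/2$, and only after averaging it over the pieces of a finite partition of the plan (Definition \ref{def:average}). This weaker hypothesis is also necessary.

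\begin{theorem}\label{thm:main}
For a $CD(K,\infty)$ space $(X,d,\m)$ the following are equivalent. In \textup{(ii)--(iv)}, $\mu_0$ and $\mu_1$ range over all absolutely continuous measures in $\P_2(X)$.
\begin{enumerate}
\item[(i)] The strict $CD(K,\infty)$ condition holds on average.
\item[(ii)] There is an optimal map from $\mu_0$ to $\mu_1$.
\item[(iii)] The plans induced by essentially injective maps form a dense $G_\delta$ subset of $\opt(\mu_0,\mu_1)$ in the weak topology.
\item[(iv)] Some $\pi\in\og(\mu_0,\mu_1)$ is induced by a map from each of its two ends.
\end{enumerate}
\end{theorem}

It remains to ask whether $\mu_1$ may be arbitrary, as in Brenier's theorem. For finite $N$ this is so in $RCD^*(K,N)$ spaces \cite{GRS} and, for boundedly supported measures, in very strict $CD^*(K,N)$ spaces \cite{Schultz2}. The corresponding theorems for $N=\infty$ in \cite{Gigli,RS,Schultz} assume that both marginals are absolutely continuous. We show that this assumption is needed, even under the Riemannian condition $RCD(K,\infty)$, which implies the very strict one.

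\begin{theorem}\label{thm:example}
For every $K\in\R$ there are a compact $RCD(K,\infty)$ space $(X,d,\m)$, with $\m$ a probability measure of full support, a Borel set $A$ with $\m(A)>0$, and a measure $\mu_1\in\P_2(X)$ with the following property. There is exactly one optimal plan from $\mu_0=\m|_A/\m(A)$ to $\mu_1$, and it divides the mass of $\mu_0$-almost every point equally between two distinct points. In particular there is no optimal map. Moreover, $X$ contains branching geodesics.
\end{theorem}

Thus Deng's theorem \cite{Deng} that $RCD(K,N)$ spaces are non-branching does not extend to $N=\infty$ either. We do not decide whether the strict condition implies the very strict one \cite[Question 2]{Schultz}. The plan in Theorem \ref{thm:strict} need not be the one given by the strict condition, and we do not claim that the entropy is convex along it.

As in \cite{RS,Schultz}, the existence proof rests on the fact that splitting of mass is visible in the entropy. We use it to bound the split mass by a second difference of the entropy. Along a discrete geodesic of almost minimal entropy, chosen in the spirit of Rajala \cite{Rajala}, these bounds telescope. The resulting plans are almost maps, and Baire's theorem gives exact ones. The space in Theorem \ref{thm:example} is a warped product of a three-dimensional ball with infinitely many spheres.

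\section{Preliminaries}

A metric measure space $(X,d,\m)$ is a complete separable metric space with a locally finite Borel measure. Absolute continuity always refers to $\m$. We write $\geo(X)$ for the space of constant speed minimising geodesics $\gamma\colon[0,1]\to X$ with the uniform distance, and $e_t(\gamma)=\gamma_t$.

\subsection{Optimal plans and discrete Wasserstein geodesics}
See \cite{Villani} for the standard facts in this subsection. Let $(\P_2(X),W_2)$ be the quadratic Wasserstein space. The set $\opt(\mu_0,\mu_1)$ of optimal plans is non-empty, compact and metrisable in the weak topology. The set $\og(\mu_0,\mu_1)$ consists of the probability measures $\pi$ on $\geo(X)$ with $(e_0,e_1)_\#\pi\in\opt(\mu_0,\mu_1)$.

A Borel map is \emph{essentially injective} if it is injective on a Borel set of full measure. We say that $\pi\in\og(\mu_0,\mu_1)$ is \emph{induced by a map from each of its two ends} if $e_0$ and $e_1$ are essentially injective with respect to $\pi$. By the Lusin--Souslin theorem this means that, for $i=0,1$, we have $\pi=(T_i)_\#\mu_i$ for a Borel map $T_i\colon X\to\geo(X)$ with $e_i\circ T_i=\id$ almost everywhere.

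A \emph{chain} is a sequence $\alpha_0,\dots,\alpha_n\in\P_2(X)$ with $W_2(\alpha_{i-1},\alpha_i)=W_2(\alpha_0,\alpha_n)/n$ for all $i$. If $n=2$, we call $\alpha_1$ a \emph{midpoint}. Replacing an inner term of a chain by any midpoint of its neighbours gives a chain, and so does inserting a midpoint between every two consecutive terms. We use two further facts.
\begin{enumerate}
\item[(F1)] Gluing optimal plans between the consecutive terms of a chain gives random points $x_0,\dots,x_n$ such that the law of $(x_0,x_n)$ is optimal and, almost surely, $d(x_i,x_j)=|i-j|\,d(x_0,x_n)/n$. This is the equality case of $d^2(x_0,x_n)\le n\sum_i d^2(x_{i-1},x_i)$.
\item[(F2)] If an optimal plan is a countable sum of non-negative measures, each summand is optimal between its own marginals. Replacing the summands by optimal plans with the same marginals gives an optimal plan.
\end{enumerate}

\subsection{Lower Ricci curvature bounds}
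Put $\Ent(\mu)=\int\rho\log\rho\dd\m$ if $\mu=\rho\m$ and $(\rho\log\rho)_+$ is integrable, and $\Ent(\mu)=\infty$ otherwise. Following \cite{Sturm,LV}, in the formulation of \cite{Schultz}, $X$ is a $CD(K,\infty)$ space if any two absolutely continuous $\mu_0,\mu_1\in\P_2(X)$ are joined by some $\pi\in\og(\mu_0,\mu_1)$ whose marginals $\mu_t=(e_t)_\#\pi$ satisfy
\begin{equation}\label{eq:CD}
\Ent(\mu_t)\le(1-t)\Ent(\mu_0)+t\Ent(\mu_1)-\frac K2t(1-t)W_2^2(\mu_0,\mu_1),\qquad t\in[0,1].
\end{equation}
It is a \emph{strict} $CD(K,\infty)$ space if $\pi$ can be chosen so that \eqref{eq:CD} holds for the marginals of $f\pi$ whenever $f\ge0$ is a bounded Borel function with $\int f\dd\pi=1$.

Bounded subsets of a $CD(K,\infty)$ space have finite measure \cite[Theorem 4.24]{Sturm}. Hence $\Ent$ is bounded below and weakly lower semicontinuous on the probability measures supported in a fixed closed ball. Let $\D$ be the set of probability measures with bounded support and finite entropy.

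In a $CD(K,\infty)$ space any two absolutely continuous measures in $\P_2(X)$ have an absolutely continuous midpoint. Indeed, cut an optimal plan into countably many pieces whose marginals have bounded supports and bounded densities, and add up the midpoints given by \eqref{eq:CD}.

\begin{definition}\label{def:average}
A $CD(K,\infty)$ space satisfies the strict $CD(K,\infty)$ condition \emph{on average} if for all $\mu_0,\mu_1\in\D$ there is $\pi\in\og(\mu_0,\mu_1)$ such that, for every finite Borel partition $\{E_j\}$ of $\geo(X)$,
\begin{equation}\label{eq:average}
\sum_jp_j\Ent(\mu^j_{1/2})\le\sum_jp_j\Big(\frac12\Ent(\mu_0^j)+\frac12\Ent(\mu_1^j)-\frac K8W_2^2(\mu_0^j,\mu_1^j)\Big).
\end{equation}
Here $p_j=\pi(E_j)$, $\mu_t^j=(e_t)_\#(\pi|_{E_j})/p_j$, and terms with $p_j=0$ are omitted.
\end{definition}

In a strict $CD(K,\infty)$ space \eqref{eq:average} holds term by term. So Theorem \ref{thm:strict} follows from Theorem \ref{thm:main}.

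An $RCD(K,\infty)$ space is a $CD(K,\infty)$ space with quadratic Cheeger energy \cite{AGS,AGMR}. We need three facts about these spaces, all for probability measures with finite second moment.
\begin{enumerate}
\item[(R1)] A complete smooth weighted manifold $(M,g,e^{-V}\mathrm{vol}_g)$ with $\mathrm{Ric}+\mathrm{Hess}\,V\ge Kg$ is $RCD(K,\infty)$ \cite{Sturm,AGS}.
\item[(R2)] A closed geodesically convex subset of an $RCD(K,\infty)$ space, with positive measure and negligible boundary, is $RCD(K,\infty)$ for the normalised restricted measure \cite[Section 6]{AGS}.
\item[(R3)] A compact measured Gromov--Hausdorff limit of compact $RCD(K,\infty)$ spaces is $RCD(K,\infty)$ \cite[Section 6]{AGS}.
\end{enumerate}

\section{The Main Theorem}

The arguments in \cite{RS,Schultz} apply the entropy inequality to one plan on several overlapping time intervals. The strict condition does not allow this, since it may select unrelated plans on different intervals. We therefore use each selected plan only once, through the following estimate. Throughout this section $X$ is a $CD(K,\infty)$ space.

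\begin{lemma}\label{lem:entropy}
Let $\mu_0,\mu_1\in\D$, let $\pi\in\og(\mu_0,\mu_1)$, and put
\[
\Delta=\Ent(\mu_0)+\Ent(\mu_1)-2\Ent(\mu_{1/2})-\frac K4W_2^2(\mu_0,\mu_1).
\]
\begin{enumerate}
\item[(a)] If $\pi$ satisfies \eqref{eq:average} for all finite partitions, then $\mu_{1/2}\in\D$ and there is a Borel map $S\colon X\to X$ with $\pi(\{\gamma_{1/2}\ne S(\gamma_0)\})\le2\Delta$.
\item[(b)] If $\Delta\ge0$ and $e_0$, $e_{1/2}$, $e_1$ are essentially injective, then $\pi$ satisfies \eqref{eq:average} for all finite partitions.
\end{enumerate}
\end{lemma}

\begin{proof}
In (a) the trivial partition gives $\Delta\ge0$. So in both cases $\mu_{1/2}\in\D$. Fix a partition $\{E_j\}$. For $t\in\{0,\frac12,1\}$ let $u_t^j$ be the density of $p_j\mu_t^j$ with respect to $\mu_t$. Then $\sum_ju_t^j=1$, and expanding the logarithm gives
\[
\sum_jp_j\Ent(\mu_t^j)=\Ent(\mu_t)-\sum_jp_j\log p_j-H_t,\qquad H_t\coloneqq-\int\sum_ju_t^j\log u_t^j\dd\mu_t\ge0.
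\]
Also $\sum_jp_jW_2^2(\mu_0^j,\mu_1^j)=W_2^2(\mu_0,\mu_1)$ by (F2). Thus \eqref{eq:average} is equivalent to
\begin{equation}\label{eq:H}
H_0+H_1-2H_{1/2}\le\Delta.
\end{equation}
In case (b) every $u_t^j$ takes only the values $0$ and $1$, so the left side vanishes. This proves (b).

For (a), let $\lambda_x$ be the conditional law of $\gamma_{1/2}$ given $\gamma_0=x$. Let $\mathcal F_k$ be the finite partition of $X$ generated by the first $k$ sets of a countable base, and put $a_k(x)=\max_{F\in\mathcal F_k}\lambda_x(F)$. For the partition $\{e_{1/2}^{-1}(F)\}_{F\in\mathcal F_k}$ we have $H_{1/2}=0$, so \eqref{eq:H} yields
\[
\int(1-a_k)\dd\mu_0\le-\int\log a_k\dd\mu_0\le H_0\le\Delta.
\]
The functions $a_k$ decrease to a function $a$ with $\int(1-a)\dd\mu_0\le\Delta$. If $a(x)>1/2$, the sets realising $a_k(x)$ are nested. Their intersection is a single point $S(x)$, of $\lambda_x$-measure $a(x)$. The map $S$ is Borel on $\{a>1/2\}$, because there $S(x)\in F$ if and only if $\lambda_x(F)>1/2$. Extend it by a constant. Then
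\[
\pi(\{\gamma_{1/2}\ne S(\gamma_0)\})\le\int_{\{a>1/2\}}(1-a)\dd\mu_0+\mu_0(\{a\le1/2\})\le2\Delta.\qedhere
\]
\end{proof}

We measure how much a plan $\sigma$ splits mass by
\[
\spl(\sigma)=\inf_T\int\min\{1,d(T(x),y)\}\dd\sigma(x,y),
\]
where $T\colon X\to X$ ranges over the Borel maps. The next lemma is of a standard kind; see \cite{BPS} for a related use of such functionals together with Baire category.

\begin{lemma}\label{lem:usc}
The functional $\spl$ is upper semicontinuous on $\opt(\mu_0,\mu_1)$, and it vanishes exactly on the plans induced by maps.
\end{lemma}

\begin{proof}
Fix $T$ and $\varepsilon>0$. By the theorems of Lusin and Tietze, the integrand agrees with a continuous $[0,1]$-valued function on $F\times X$, for a compact $F$ with $\mu_0(F)>1-\varepsilon$. So on $\opt(\mu_0,\mu_1)$ the integral is a uniform limit of continuous functions of $\sigma$, and $\spl$ is an infimum of continuous functions. If $\spl(\sigma)=0$, there are Borel maps $T_k$ with $T_k(x)\to y$ for $\sigma$-almost every $(x,y)$, and $\lim_kT_k$ induces $\sigma$. The converse is clear.
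\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Consider the property
\begin{equation}\label{eq:approx}
\inf\{\spl(\sigma):\sigma\in\opt(\mu_0,\mu_1)\}=0\qquad\text{for all }\mu_0,\mu_1\in\D.
\end{equation}
Clearly (iv)$\Rightarrow$(ii)$\Rightarrow$\eqref{eq:approx}. We prove (i)$\Rightarrow$\eqref{eq:approx}$\Rightarrow$(iii)$\Rightarrow$(iv)$\Rightarrow$(i).

\medskip
{\bf Step 1:} \emph{\textup{(i)} implies \eqref{eq:approx}.}
Let $\mu_0,\mu_1\in\D$, $W=W_2(\mu_0,\mu_1)$ and $n\ge2$. By (F1), the terms of all chains from $\mu_0$ to $\mu_1$ are supported in one closed ball. By \eqref{eq:CD} there is such a chain with $n$ steps and all terms in $\D$. We can therefore choose a chain $\mu_0=\alpha_0,\dots,\alpha_n=\mu_1$ in $\D$ for which $\sum_{i=1}^{n-1}\Ent(\alpha_i)$ is within $1/n$ of its infimum over all such chains.

We replace its inner terms one at a time. Put $\beta_0=\mu_0$. For $i=1,\dots,n-1$ let $\pi_i\in\og(\beta_{i-1},\alpha_{i+1})$ be given by Definition \ref{def:average}, and put $\beta_i=(e_{1/2})_\#\pi_i\in\D$. By induction $\beta_0,\dots,\beta_i,\alpha_{i+1},\dots,\alpha_n$ is a chain. In particular $W_2(\beta_{i-1},\alpha_{i+1})=2W/n$, and the quantity in Lemma \ref{lem:entropy} for $\pi_i$ is
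\[
\Delta_i=\Ent(\beta_{i-1})+\Ent(\alpha_{i+1})-2\Ent(\beta_i)-KW^2/n^2.
\]
Summation gives
\begin{align*}
\sum_{i=1}^{n-1}\Delta_i\le{}&\big(\Ent(\mu_0)-\Ent(\alpha_1)\big)+\big(\Ent(\mu_1)-\Ent(\beta_{n-1})\big)\\
&+\sum_{i=1}^{n-1}\big(\Ent(\alpha_i)-\Ent(\beta_i)\big)+\frac{|K|W^2}n.
\end{align*}
The sum on the right is at most $1/n$, since $\beta_0,\dots,\beta_{n-1},\mu_1$ is a competing chain. As $W_2(\mu_0,\alpha_1)=W_2(\beta_{n-1},\mu_1)=W/n$, lower semicontinuity shows that the first two brackets have non-positive upper limits as $n\to\infty$. Since $\Delta_i\ge0$, we conclude that $\sum_i\Delta_i\to0$.

Glue the plans $(e_0,e_{1/2})_\#\pi_i$ and an optimal plan from $\beta_{n-1}$ to $\mu_1$. By (F1) we get random points $x_0,\dots,x_n$ such that the law $\sigma_n$ of $(x_0,x_n)$ is optimal. Let $S_i$ be the map given by Lemma \ref{lem:entropy}(a) for $\pi_i$. Outside an event of probability at most $2\sum_i\Delta_i$ we have $x_{n-1}=S_{n-1}\circ\dots\circ S_1(x_0)$. The mean of $d(x_{n-1},x_n)$ is at most $W/n$. Hence
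\[
\spl(\sigma_n)\le2\sum_{i=1}^{n-1}\Delta_i+\frac Wn\longrightarrow0.
\]

\medskip
{\bf Step 2:} \emph{\eqref{eq:approx} implies \textup{(iii)}.}
Let $\mu_0,\mu_1\in\P_2(X)$ be absolutely continuous, $\sigma\in\opt(\mu_0,\mu_1)$ and $\varepsilon,r>0$. Choose bounded Borel sets $G_0,G_1$ such that the density of $\mu_i$ is bounded on $G_i$ and $\sigma(G_0\times G_1)>1-\varepsilon$. Partition $G_0$ into countably many Borel sets $B_j$ of diameter at most $r$.

Each non-zero measure $\sigma_j=\sigma|_{B_j\times G_1}$ has normalised marginals in $\D$. By \eqref{eq:approx} there are an optimal plan $\sigma_j'$ with the same marginals as $\sigma_j$ and a Borel map $T_j$ with
\[
\int\min\{1,d(T_j(x),y)\}\dd\sigma_j'\le\varepsilon\,\sigma_j(X\times X).
\]
Replace every $\sigma_j$ by $\sigma_j'$ and keep the rest of $\sigma$. By (F2) this gives $\sigma'\in\opt(\mu_0,\mu_1)$. The $B_j$ are disjoint, so the $T_j$ combine into one map, and $\spl(\sigma')<2\varepsilon$.

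The measures $\sigma_j$ and $\sigma_j'$ are concentrated on $B_j\times X$ and have the same second marginal. So $|\int f\dd\sigma-\int f\dd\sigma'|\le2r$ for every bounded $1$-Lipschitz $f$. Letting $r\to0$ shows that $\{\spl<2\varepsilon\}$ is dense in $\opt(\mu_0,\mu_1)$. It is open by Lemma \ref{lem:usc}. By Baire's theorem, the plans induced by maps from $\mu_0$ form a dense $G_\delta$ set. By symmetry, so do the plans induced by maps from $\mu_1$. The intersection of these two sets is the set in (iii).

\medskip
{\bf Step 3:} \emph{\textup{(iii)} implies \textup{(iv)}.}
Since $X$ need not be geodesic, we cannot simply select a geodesic from each point to its image. Put $I_k=2^{-k}\mathbb Z\cap[0,1]$. We construct Borel maps $T_t^k\colon X\to X$, $t\in I_k$, such that:
\begin{itemize}
\item $T_0^k=\id$, and $T_1^k$ is an essentially injective optimal map from $\mu_0$ to $\mu_1$;
\item $(T_t^k)_\#\mu_0\ll\m$ for all $t\in I_k$;
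\item $d(T_s^kx,T_t^kx)=|s-t|\,d(x,T_1^kx)$ for $\mu_0$-almost every $x$ and all $s,t\in I_k$.
\end{itemize}
For $k=0$ use (iii). Given the maps of level $k$, choose a countable Borel partition $\Q_k$ of $X$, refining $\Q_{k-1}$ if $k\ge1$, such that all the sets $T_t^k(Q)$ with $Q\in\Q_k$ and $t\in I_k$ have diameter at most $2^{-k}$.

If $\mu_0(Q)>0$, the normalised measures $(T_t^k)_\#(\mu_0|_Q)$, $t\in I_k$, form a chain of absolutely continuous measures. Insert absolutely continuous midpoints, and join consecutive terms by essentially injective optimal maps. Their successive compositions define the maps $T_t^{k+1}$ on $Q$. The measures $(T_1^k)_\#(\mu_0|_Q)$, $Q\in\Q_k$, are mutually singular, so $T_1^{k+1}$ is essentially injective. The other properties follow from (F1) and (F2). By construction,
\begin{equation}\label{eq:preserved}
(T_t^l)_\#(\mu_0|_Q)=(T_t^k)_\#(\mu_0|_Q)\qquad\text{for }l\ge k,\ Q\in\Q_k,\ t\in I_k.
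\end{equation}

It follows that $d(T_t^lx,T_t^kx)\le2^{-k}$ almost everywhere. So for each dyadic $t$ the maps $T_t^l$ converge uniformly, off a null set, to a map $T_t$. By completeness, for almost every $x$ the function $t\mapsto T_tx$ extends to a geodesic $T(x)$. The map $T$ is Borel, $e_0\circ T=\id$, and $T_\#\mu_0\in\og(\mu_0,\mu_1)$.

Identity \eqref{eq:preserved} passes to the limit. Hence for each $k$ the measures $(T_1)_\#(\mu_0|_Q)$, $Q\in\Q_k$, are concentrated on pairwise disjoint Borel sets. Off a null set, two points with the same image under $T_1$ therefore lie in the same element of every $\Q_k$, and so they coincide. Thus $T_\#\mu_0$ is induced by a map from each end.

\medskip
{\bf Final step:} \emph{\textup{(iv)} implies \textup{(i)}.}
Let $\mu_0,\mu_1\in\D$, and let $\mu_{1/2}$ be a midpoint satisfying \eqref{eq:CD}. Concatenate the plans given by (iv) for $(\mu_0,\mu_{1/2})$ and $(\mu_{1/2},\mu_1)$. By (F1) the result belongs to $\og(\mu_0,\mu_1)$. For this plan $\Delta\ge0$, and each of $\gamma_0$, $\gamma_{1/2}$, $\gamma_1$ almost surely determines $\gamma$. Lemma \ref{lem:entropy}(b) gives (i).
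\end{proof}

\section{The Counterexample}

We first build a $C^1$ function on $\R^3$ whose gradient lines, started from a set of positive measure, branch without having merged. The construction moves the squares of a Cantor set one generation at a time. This is a known device for producing non-uniqueness in ordinary differential equations; see for example Kumar \cite{Kumar}. We then attach warped spheres so that the gradient lines lift to geodesics. Spheres of large dimension absorb the negative curvature created by the warping, as in the examples of Pan and Wei \cite{PW}. Here their dimensions tend to infinity.

Write points of $\R^3$ as $b=(s,z)$ with $z=(z_1,z_2)\in\R^2$. Let $\Lambda\ge40$ be a large integer and $\ell_n=\Lambda^{-n}$ for $n\ge1$. The notation $f\lesssim g$ means $f\le C(\log\Lambda)^Cg$ for an absolute constant $C$. Norms of functions are supremum norms.

Define a Cantor set $E\subset\R^2$ as follows. The only square of generation $1$ is $\ell_1[-1,1]^2$. Each square of generation $n$ is replaced by its four corner squares, whose sides are $(1-2^{-n})/2$ times its own. The limit set $E$ has area $4\ell_1^2\prod_n(1-2^{-n})^2>0$.

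\begin{lemma}\label{lem:flow}
For all large $\Lambda$ there are smooth functions $h_n\colon\R^3\to\R$, $n\ge1$, with pairwise disjoint supports in $[-1,1]\times[-2,2]^2$, such that
\begin{equation}\label{eq:hn}
\|\partial_s^jD_z^kh_n\|\lesssim16^n\Lambda^{(k-2)n}\qquad(j+k\le3).
\end{equation}
The function $U=s+\sum_nh_n$ is $C^1$ and $\frac12\le\partial_sU\le\frac32$, so the integral curves of $\nabla U$ are graphs $s\mapsto(s,z(s))$. It is smooth off $\{s=0\}$, and the following hold.
\begin{enumerate}
\item[(a)] There is a continuous injection $\zeta\colon E\to[-\ell_1,\ell_1]$ such that, for $s_0\le-1$ and $z\in E$, the integral curve from $(s_0,z)$ reaches the plane $\{s=0\}$ at $(0,\zeta(z),0)$.
\item[(b)] For $|c|\le\ell_1$, two integral curves leave $(0,c,0)$ and satisfy $z(s)=(c,\ell_1)$ and $z(s)=(c,-\ell_1)$, respectively, for $s\ge1$.
\end{enumerate}
Along all these curves $z(s)\in\ell_1[-1,1]^2$.
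\end{lemma}

We prove the lemma after the theorem.

\begin{proof}[Proof of Theorem \ref{thm:example}]
By rescaling the distance, it suffices to treat $K=1$.

\medskip
{\bf Step 1:} \emph{The warping functions.}
Put $q_n=2\partial_sh_n+|\nabla h_n|^2$. The supports of the $h_n$ are disjoint, so $|\nabla U|^2=1+\sum_nq_n$. By \eqref{eq:hn},
\[
\|D^kq_n\|\lesssim2^{8n}\Lambda^{(k-2)n}\qquad(k=0,1,2).
\]
For large $\Lambda$ we have $4^n\|q_n\|\le1/2$ for all $n$, and we define $w_n$ by
\[
e^{-2w_n}=1-4^nq_n\in[\tfrac12,\tfrac32].
\]
Then $w_n$ is smooth, its support is contained in that of $h_n$, and
\begin{gather}
\|\nabla w_n\|\lesssim2^{10n}\Lambda^{-n},\qquad\|D^2w_n\|\lesssim2^{10n},\label{eq:wn}\\
|\nabla U|^2+\sum_n4^{-n}e^{-2w_n}=\frac43\eqqcolon v^2.\label{eq:eikonal}
\end{gather}

\medskip
{\bf Step 2:} \emph{The space.}
Put $N_n=\Lambda^n$ and $r_n=10\cdot2^{-n}$. Let $(S_n,g_n)$ be the unit sphere of dimension $N_n$, with uniform probability measure $\omega_n$. On $\R^3\times S_1\times\dots\times S_k$ consider the complete metric and the measure
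\[
g=g_{\R^3}+\sum_{n\le k}r_n^2e^{2w_n(b)}g_n,\qquad e^{-|b|^2}\dd b\otimes\omega_1\otimes\dots\otimes\omega_k.
\]
The measure is a constant multiple of $e^{-V}\mathrm{vol}_g$, where $V=|b|^2+\sum_{n\le k}N_nw_n$.

Near any point at most one of $w_1,\dots,w_k$ is non-zero, so the formulas for a single warped product \cite[Section 9.J]{Besse} apply. The tensors $\mathrm{Ric}$ and $\mathrm{Hess}\,V$ have no mixed terms between different factors. For unit vectors $Y$ tangent to $\R^3$ and $Z$ tangent to $S_n$,
\begin{align*}
\mathrm{Ric}(Y,Y)&=-\sum_{n\le k}N_n\big(D^2w_n(Y,Y)+(\nabla w_n\cdot Y)^2\big),\\
\mathrm{Hess}\,V(Y,Y)&=2+\sum_{n\le k}N_nD^2w_n(Y,Y),\\
\mathrm{Ric}(Z,Z)&=(N_n-1)r_n^{-2}e^{-2w_n}-\operatorname{tr}D^2w_n-N_n|\nabla w_n|^2,\\
\mathrm{Hess}\,V(Z,Z)&=2b\cdot\nabla w_n+N_n|\nabla w_n|^2.
\end{align*}
The terms $N_nD^2w_n$ cancel in the sum, and we obtain
\begin{align*}
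(\mathrm{Ric}+\mathrm{Hess}\,V)(Y,Y)&\ge2-\sum_nN_n\|\nabla w_n\|^2,\\
(\mathrm{Ric}+\mathrm{Hess}\,V)(Z,Z)&\ge\frac{\Lambda^n-1}{200}-\|\operatorname{tr}D^2w_n\|-6\|\nabla w_n\|.
\end{align*}
By \eqref{eq:wn}, $N_n\|\nabla w_n\|^2\lesssim2^{20n}\Lambda^{-n}$, and the two norms in the last line are $\lesssim2^{10n}$. We fix $\Lambda$ so large that both right sides are at least $1$, for every $n$. By (R1) the manifold, with its measure normalised, is $RCD(1,\infty)$.

Let $B\subset\R^3$ be the closed ball of radius $10$ about the origin, and $M_k=B\times S_1\times\dots\times S_k$. All $w_n$ vanish outside $B$ and near $\partial B$. So the nearest point projection onto $B$ strictly shortens any curve that has its ends in $M_k$ and leaves $M_k$. Thus $M_k$ is geodesically convex, and it is $RCD(1,\infty)$ by (R2).

Let $X=B\times\prod_{n\ge1}S_n$, with points $x=(b,\xi_1,\xi_2,\dots)$. Let $\m$ be the normalisation of $e^{-|b|^2}\dd b\otimes\bigotimes_n\omega_n$. Pull the distance of $M_k$ back to a pseudodistance $d_k$ on $X$. Then
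\[
d_k\le d_{k+1}\le d_k+5r_{k+1},
\]
so $d_k$ converges uniformly to a distance $d$. This distance is continuous for the compact product topology, and hence induces it. In particular $\m$ has full support. The projections $X\to M_k$ are onto, preserve the measures, and have distortion tending to zero. Therefore $(X,d)$ is a compact geodesic space, and by (R3) $(X,d,\m)$ is $RCD(1,\infty)$.

\medskip
{\bf Step 3:} \emph{A family of geodesics.}
Let $\theta_n$ be the distance of $\xi_n$ from the north pole of $S_n$, and put
\[
u(x)=U(b)+\sum_n2^{-n}r_n\theta_n.
\]
Since $d=\sup_kd_k$, a curve $\eta(t)=(b(t),\xi_1(t),\dots)$ is $v$-Lipschitz if and only if its components are Lipschitz and
\begin{equation}\label{eq:speed}
|\dot b|^2+\sum_nr_n^2e^{2w_n(b)}|\dot\xi_n|^2\le v^2\qquad\text{for almost every }t.
\end{equation}
Along such a curve the terms of $u$ have summable Lipschitz constants, so we may differentiate term by term. The Cauchy--Schwarz inequality, \eqref{eq:eikonal} and \eqref{eq:speed} give
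\[
\frac{\mathrm d}{\mathrm dt}u(\eta)=\nabla U\cdot\dot b+\sum_n\big(2^{-n}e^{-w_n}\big)\big(r_ne^{w_n}\dot\theta_n\big)\le v^2.
\]
Hence $u$ is $v$-Lipschitz. Equality holds almost everywhere if and only if
\begin{equation}\label{eq:system}
\dot b=\nabla U(b),\qquad|\dot\xi_n|=\dot\theta_n=\tfrac1{10}e^{-2w_n(b)}\quad\text{for all }n.
\end{equation}
The second condition says that $\xi_n$ moves south along a meridian at the given speed. Conversely, by \eqref{eq:eikonal} every solution of \eqref{eq:system} satisfies \eqref{eq:speed}, and $u$ grows along it at rate $v^2$. It is therefore a minimising geodesic of speed $v$.

Let
\[
A=\{x\in X: s\in[-2,-1],\ z\in E,\ 0<\theta_n\le2\text{ for all }n\}.
\]
Since $\int\cos^2\theta_n\dd\omega_n=1/(N_n+1)$ and $\cos2<-2/5$, Chebyshev's inequality gives $\omega_n(\{\theta_n>2\})\le7\Lambda^{-n}$. These numbers have sum less than $1$, so $\m(A)>0$.

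For $x\in A$, Lemma \ref{lem:flow} gives two solutions $\eta_x^\pm\colon[0,6]\to X$ of \eqref{eq:system} starting at $x$. Their base curves follow the curve in (a) and then one of the two curves in (b). They exist up to time $6$, because $s$ increases by at most $9$ and each $\theta_n$ by at most $0.9$, so neither $\partial B$ nor a south pole is reached. At time $6$ we have $s\ge1$, and the $z$-coordinate is $(\zeta(z),\pm\ell_1)$. Thus the geodesics $\eta_x^+$ and $\eta_x^-$ agree until they reach $\{s=0\}$ and have different endpoints $y^\pm(x)=\eta_x^\pm(6)$. So $X$ contains branching geodesics. The maps $y^\pm$ are Borel, and we define
\[
\mu_0=\frac{\m|_A}{\m(A)},\qquad\sigma=\frac12(\id,y^+)_\#\mu_0+\frac12(\id,y^-)_\#\mu_0.
\]
Let $\mu_1$ be the second marginal of $\sigma$.

\medskip
{\bf Final step:} \emph{$\sigma$ is the only optimal plan.}
Every plan $\sigma'$ from $\mu_0$ to $\mu_1$ satisfies
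\[
\Big(\int d^2\dd\sigma'\Big)^{1/2}\ge\int d\dd\sigma'\ge\frac1v\Big(\int u\dd\mu_1-\int u\dd\mu_0\Big)=6v,
\]
with equality for $\sigma$. So $\sigma$ is optimal. Moreover, every optimal plan is concentrated on pairs $(x',y)$ such that $x'\in A$, $y=y^\pm(x)$ for some $x\in A$ and some sign, and
\[
d(x',y)=6v,\qquad u(y)-u(x')=6v^2.
\]
We claim that then $x'=x$. Write $(s,z)$ and $(s',z')$ for the base points of $x$ and $x'$. A geodesic $\eta\colon[0,6]\to X$ from $x'$ to $y$ solves \eqref{eq:system}, by Step 3.

Since $U$ is smooth on $\{s>0\}$, the base curves of $\eta$ and $\eta_x^\pm$ agree backwards from time $6$ until they reach $(0,\zeta(z),0)$. By Lemma \ref{lem:flow}(a) this point is also $(0,\zeta(z'),0)$, so $z'=z$. The two base curves therefore run along the same graph, with the same velocity field and the same endpoint, for the same length of time. As $\partial_sU>0$, they coincide. Now \eqref{eq:system} shows that $x$ and $x'$ have the same angles $\theta_n$. Their $n$-th spherical components lie on the meridian through that of $y$, which is not a pole. This proves the claim.

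Thus $x\in A$ is determined by $y^\pm(x)$, and every optimal plan is the image of $\mu_1$ under $y^\pm(x)\mapsto(x,y^\pm(x))$. So it equals $\sigma$. Since $y^+(x)\ne y^-(x)$ for all $x\in A$, the theorem follows.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:flow}]
We describe three gradient flows in the plane for each $n$, and then realise all of them by the gradient lines of one function. Distances in the plane are taken in the supremum norm.

\medskip
{\bf Step 1:} \emph{The planar flows.}
Fix $n$ and put $\varepsilon=2^{-n}$. The four corner squares $P_j$ of $[-1,1]^2$ with side $1-\varepsilon$ have centres $c_j=\frac{1+\varepsilon}2(\pm1,\pm1)$ and mutual distance $2\varepsilon$. Choose cut-offs $\chi_j$ equal to $1$ near $P_j$, supported in its $\varepsilon/2$-neighbourhood, with $\|D^k\chi_j\|\le C\varepsilon^{-k}$ for $k\le3$. Put
\[
\Psi_1(z)=-\frac\kappa2\sum_j\chi_j(z)|z-c_j|^2,\qquad\kappa=\log\frac{(1-\varepsilon)\Lambda}2,
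\]
where $|\cdot|$ is the Euclidean norm. The time-one flow of $\nabla\Psi_1$ shrinks $P_j$ homothetically onto $c_j+\Lambda^{-1}[-1,1]^2$.

Write $c_j=(c_{j,1},c_{j,2})$ and put $c_j'=(c_{j,1}+\frac18\operatorname{sign}c_{j,2},0)$. The four segments $[c_j,c_j']$ have mutual distance at least $1/5$. Choose cut-offs $\tilde\chi_j$ equal to $1$ on the $1/40$-neighbourhood of $[c_j,c_j']$, supported in its $1/20$-neighbourhood, with $C^3$ norms bounded by an absolute constant. Put
\[
\Psi_2(z)=\sum_j\tilde\chi_j(z)\,(c_j'-c_j)\cdot z.
\]
The time-one flow of $\nabla\Psi_2$ translates the shrunken squares onto $c_j'+\Lambda^{-1}[-1,1]^2$. These squares are centred on the $z_1$-axis, and their concentric doubles are disjoint subsets of $[-1,1]^2$. During both flows the squares stay in $[-1,1]^2$.

Define \emph{cells} inductively. The only cell of generation $1$ is $\ell_1[-1,1]^2$. A cell $c+\ell_n[-1,1]^2$ of generation $n$ contains the four cells $c+\ell_nc_j'+\ell_{n+1}[-1,1]^2$ of generation $n+1$. The cells of one generation are centred on the $z_1$-axis and have disjoint doubles. Summing over the centres $c$ of generation $n$, set
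\[
\psi_{n,i}(z)=\sum_c\ell_n^2\,\Psi_i\Big(\frac{z-c}{\ell_n}\Big),\qquad i=1,2.
\]
Fix a smooth $\chi\colon\R\to[0,1]$ equal to $1$ on $[-1,1]$ and supported in $[-2,2]$, and set
\[
\psi_{n,3}(z)=\frac{\log\Lambda}2\,z_2^2\,\chi(z_1)\chi(z_2/\ell_n).
\]
For $|z_1|\le1$, the time-one flow of $\nabla\psi_{n,3}$ moves $(z_1,\pm\ell_{n+1})$ vertically to $(z_1,\pm\ell_n)$. All three functions are supported in $[-2,2]^2$, and
\begin{equation}\label{eq:psi}
\|D^k\psi_{n,i}\|\lesssim2^{kn}\Lambda^{(k-2)n}\qquad(0\le k\le3).
\end{equation}

\medskip
{\bf Step 2:} \emph{The function $U$.}
Fix non-negative smooth functions $a_1,a_2,a_3$ of integral $1$, compactly supported in $(-2,-\frac32)$, $(-\frac32,-1)$ and $(1,2)$ respectively. Let $\varphi_i(\tau,\lambda)$ be the flow of the vector field $a_i$ on $\R$, started at $\tau$ and run for time $\lambda$. A flow preserves its own vector field, so
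\begin{equation}\label{eq:flowid}
\partial_\lambda\varphi_i=a_i(\tau)\,\partial_\tau\varphi_i.
\end{equation}
The smooth function $G_i=\varphi_i-\tau$ vanishes when $\lambda=0$ and when $a_i(\tau)=0$. Define
\[
h_n(s,z)=2^{-n}\sum_{i=1}^3G_i\big(2^ns,\,4^n\psi_{n,i}(z)\big).
\]
It has compact support in $\{2^{-n}<|s|<2^{1-n}\}\times[-2,2]^2$.

For large $\Lambda$ we have $4^n\|\psi_{n,i}\|\le1$. For $|\lambda|\le1$ the derivatives of $G_i$ up to order three are bounded, and $|\partial_\tau^jG_i|\le C|\lambda|$ for $j\le3$. The chain rule and \eqref{eq:psi} therefore give
\[
\|\partial_s^jD_z^kh_n\|\lesssim2^{(j+k+1)n}\Lambda^{(k-2)n}\qquad(j+k\le3),
\]
which implies \eqref{eq:hn}. So for large $\Lambda$ the series $\sum_nh_n$ converges in $C^1$ and $|\partial_sU-1|\le1/2$. The series is locally finite off $\{s=0\}$.

\medskip
{\bf Final step:} \emph{The integral curves.}
By \eqref{eq:flowid}, the integral curves of $\nabla U$ are the graphs of the solutions of
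\[
\frac{\mathrm dz}{\mathrm ds}=\frac{\nabla_zU}{\partial_sU}=\sum_n\sum_{i=1}^32^na_i(2^ns)\,\nabla\psi_{n,i}(z).
\]
The right side is continuous, and it vanishes for $s=0$ and for $|s|\ge1$. As $s$ crosses $[-2^{1-n},-2^{-n}]$, a solution undergoes the time-one flow of $\nabla\psi_{n,1}$ and then that of $\nabla\psi_{n,2}$. By induction, the flow from $s=-1$ to $s=-2^{1-n}$ maps the squares of generation $n$ of $E$ onto distinct cells of generation $n$, each by a translation and a dilation. The cells are nested, disjoint within each generation, and centred on the axis, and their diameters tend to zero. So the solution starting from $z\in E$ converges as $s\uparrow0$ to a point $(\zeta(z),0)$, and $\zeta$ is continuous and injective. This is (a).

As $s$ crosses $[2^{-n},2^{1-n}]$, a solution undergoes the time-one flow of $\nabla\psi_{n,3}$. Hence for $|c|\le\ell_1$ and each sign there is a solution on $(0,\infty)$ with $z(2^{1-n})=(c,\pm\ell_n)$ for all $n$. It tends to $(c,0)$ as $s\downarrow0$. This is (b).
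\end{proof}

\end{document}
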